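\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{{\mathbb Z}} \def\R{{\mathbb R}} \def\P{{\mathbb P}} \def\E{{\mathbb E}}
\def\cJ{{\mathcal J}} \def\cK{{\mathcal K}} \def\cN{{\mathcal N}}
\def\cP{{\mathcal P}} \def\cC{{\mathcal C}}
\def\gep{{\varepsilon}}

\begin{document}

\title{On the displacement of conservative walks in disordered media:\\
a universal gap below ballistic transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider stationary nearest-neighbour walks on $\Z^d$, $d\geq3$, whose law has enough
lattice symmetry and is supermultiplicative, up to a constant, when two paths are joined at a
cut point. We prove that there is an $\gep>0$, depending on the dimension only, such that
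every such walk has mean-square displacement $O(n^{2-\gep})$ after $n$ steps. No noise,
reversibility, mixing or small parameter is assumed. We give two applications: (1) the cycles
of the interchange process are polynomially sub-ballistic at every time $\beta$, with an
exponent that does not depend on $\beta$; (2) so are the trajectories of every symmetric,
elliptic, measure-preserving lattice gas with independent scatterers, also when collisions
alter the scatterers. The proof joins pieces of three independent fast trajectories so as to
form a corner that is visible on most scales, and shows that no stationary process has room
for that many corners.

\vskip 0.5truecm
\noindent
\emph{AMS subject classifications.} 60K37, 60K35, 82C41, 28A75.
\end{abstract}

\section{Introduction and main results}
\label{S1}

\subsection{Background}

Think of a particle that travels through a disordered medium according to a deterministic rule
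that preserves volume in phase space. All the randomness sits in the initial condition, so the
particle is bound by its own history each time it returns to a place where it has been before.
In three or more dimensions one expects it either to be trapped or to diffuse. Proofs of this
picture are perturbative: they compare the motion with a random walk in a regime where returns
are rare.

Away from such regimes a more basic question arises. \emph{Does disorder always slow the
particle down by a power of the time?} The difficulty is that the particle might remember its
direction through a tangle of self-intersections that it keeps renewing. Forcing it out of a
tangle of width $w$ has a cost that is exponential in $w$, so local surgery of this kind does
not yield a power. We show that for a large class of models the answer is yes, and that the
power does not depend on the model.

The remainder of Section \ref{S1} introduces this class, reviews earlier work and states three
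theorems. Section \ref{S2} collects geometric tools, and Section \ref{S3} shows that a fast path
has many points around which it is flat. The general theorem is proved in Section \ref{S4} and
the two applications in Section \ref{S5}.

\subsection{The model}
\label{S1.2}

Throughout, $d\geq3$. A \emph{path} is a finite nearest-neighbour sequence
$\gamma=(\gamma_0,\dots,\gamma_m)$ in $\Z^d$. It may intersect itself, and the set of sites it
visits is its \emph{range}. Let $(\xi_k)_{k\in\Z}$ be a stationary sequence with values in
$\{\pm e_1,\dots,\pm e_d\}$, and define $X$ by $X_0=0$ and $X_k-X_{k-1}=\xi_k$. Put
\begin{equation}
p(\gamma)=\P\big(\xi_k=\gamma_k-\gamma_{k-1},\ 1\leq k\leq m\big),
\qquad D_n=\max_{0\leq k\leq n}|X_k|,
\end{equation}
with $|\cdot|$ the Euclidean norm. We make two assumptions.
\begin{itemize}
\item[(A1)] \emph{Symmetry.} There is a group $G$ of signed permutation matrices, leaving no
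non-trivial subspace of $\R^d$ invariant, such that $p(\sigma\gamma)=p(\gamma)$ for all
$\sigma\in G$ and all paths $\gamma$.
\item[(A2)] \emph{Gluing at cut points.} There is a $c\in(0,1]$ with the following property.
Suppose that $\gamma$ ends at the site $x$ where $\gamma'$ starts, that each of them visits $x$
only once, and that they have no other site in common. Then their concatenation satisfies
\begin{equation}
p(\gamma\gamma')\geq c\,p(\gamma)\,p(\gamma').
\end{equation}
\end{itemize}
Assumption (A2) is natural in an independent medium, where disjoint paths probe different
scatterers. It puts no restriction on what happens at self-intersections. We have two examples
in mind.

\medskip\noindent
{\bf I. The interchange process.} Put one particle on each site of $\Z^d$ and an independent
Poisson clock of rate $1$ on each edge. When a clock rings, the two particles on its edge are
exchanged. Let $\pi_\beta(x)$ be the position at time $\beta>0$ of the particle that started at
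$x$. The cycle of the random permutation $\pi_\beta$ through the origin consists of the iterates
$\pi_\beta^k(0)$.

\medskip\noindent
{\bf II. Conservative lattice gases.} Let $(S,m)$ be a probability space of particle states,
with a measurable velocity map $v\colon S\to\{\pm e_1,\dots,\pm e_d\}$, and let $(\Omega,\nu)$ be
a probability space of scatterer states. The collision rule is a measurable map $\Phi$ of
$S\times\Omega$ to itself that preserves $m\otimes\nu$. Initially the particle is at $0$, its
state has law $m$, and the sites carry scatterers with law $\nu$, all independently. A particle
in state $s$ moves by $v(s)$, after which $\Phi$ is applied to its state and to that of the
scatterer it has reached. The gas is \emph{elliptic} with constant $c\in(0,1]$ if, for every
$s\in S$, the particle state after a collision with a $\nu$-distributed scatterer has a law
that dominates $c\,m$ on the set $\{s'\colon v(s')\neq-v(s)\}$.

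For instance, let $S=\{\pm e_1,\dots,\pm e_d\}$ with the uniform law. Let a scatterer $\omega$
be a uniformly chosen rotation of the cube with probability $q>0$, and the identity otherwise.
The rules $\Phi(s,\omega)=(\omega s,\omega)$ and $\Phi(s,\omega)=(\omega s,\omega^{-1})$ give
fixed and flipping rotators. Both are symmetric and elliptic with $c=q$. The mirror model of
\cite{EGH} is another instance. In general, $S$ and $\Omega$ may be continuous spaces.

\subsection{Earlier results}

T\'oth \cite{T93} related the cycles of $\pi_\beta$ to the quantum Heisenberg ferromagnet, and
conjectured that infinite cycles exist for $d\geq3$ and large $\beta$. For small $\beta$ the
cycles are confined to subcritical percolation clusters. For $d\geq5$ and large $\beta$, Elboim
and Sly \cite{ES} proved that infinite cycles exist and that the walk exploring a cycle is
diffusive. See \cite{IC} for recent progress on the conjecture.

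Lattice gases of type II go back to Gunn and Ortu\~no \cite{GO} and to Ruijgrok and Cohen
\cite{RC}; a recent survey is \cite{K26}. Elboim, Gloria and Hern\'andez \cite{EGH} proved
diffusive behaviour for mirrors of small density $q$ in $d\geq4$, up to time
$\exp[\log^2(1/q)]$. Lutsko and T\'oth \cite{LT} proved an invariance principle for the random
Lorentz gas in a low-density limit. For random walks in divergence-free environments there are
non-perturbative diffusive bounds (Kozma and T\'oth \cite{KT}, T\'oth \cite{T26}), but these rely
on the fresh noise that the walk receives at each step.

The closest non-perturbative results concern a different model, the self-avoiding walk.
Duminil-Copin and Hammond \cite{DH} proved that its displacement is $o(n)$. Arik\"ok,
Panagiotis, Pischke and Powell \cite{APPP} improved this on $\Z^d$ to $n/\exp[a\log^*n]$, with
$a>0$ and $\log^*$ the iterated logarithm. See also \cite{SQ} for the square lattice. To our
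knowledge, the literature contains no power-saving bound for the cycles of the interchange
process at intermediate $\beta$, nor one that covers the gases in II.

\subsection{Main results}

\begin{theorem}
\label{main}
For every $d\geq3$ there exist $\gep\in(0,\frac12)$ and $n_0<\infty$, depending on $d$ only,
such that under {\rm (A1)} and {\rm (A2)} the following hold for all integers
$n\geq\max\{n_0,c^{-50}\}$.\\
(i) $\P(D_n\geq n^{1-\gep})\leq n^{-\gep}$. In particular, $\E(D_n^2)\leq2n^{2-\gep}$.\\
(ii) The probability that $(X_k\cdot e_1)_{k\geq1}$ reaches $n$ before it takes a value $\leq0$
is at most $2n^{-\gep}$.
\end{theorem}

\begin{theorem}
\label{inter}
Let $d\geq3$ and let $\gep$ be as in Theorem \ref{main}. For every $\beta>0$ there is a
$C_{d,\beta}<\infty$ such that
\begin{equation}
\E\Big(\max_{0\leq k\leq n}|\pi_\beta^k(0)|^2\Big)\leq C_{d,\beta}\,n^{2-\gep/2}
\qquad\forall\,n\geq1.
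\end{equation}
\end{theorem}

\begin{theorem}
\label{gas}
Let $d\geq3$. If a conservative lattice gas is elliptic with constant $c$ and the law of its
trajectory satisfies {\rm (A1)}, then the conclusions of Theorem \ref{main} hold for this
trajectory.
\end{theorem}

Theorem \ref{main}(i) says that displacement exponents in $(1-\gep,1]$ occur nowhere in the
class. By the Borel--Cantelli lemma along powers of $2$, it also gives $D_n=O(n^{1-\gep})$ almost
surely. Part (ii) bounds the transmission coefficient of a slab. The bounds set in at a time
that is polynomial in $1/c$, which for rotators means polynomial in the mean free path. Our
$\gep$ is very small, and we do not reach the diffusive exponent. The proof does not cover
$d=2$.

The idea of the proof is as follows. Suppose that the walk has a fair chance to travel a
distance $r$ in time $r^{1+\delta}$. Then its range is nearly one-dimensional, and so it is close
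to a line on most scales around many of its points. Take two independent copies and turn one of
them, so that the two lines are transverse on a fraction $0.59$ of the scales between $t=r^{1/3}$
and $r$. Following the first copy up to a flat point and the second copy from a flat point
onwards produces a corner on all these scales. In any path, such corners have density at most
$t^{-1.15}$ in time.

To apply (A2) we need the two copies to be disjoint. We therefore link them by a piece of a
third copy, of diameter about $t$. The relative position of the first two copies then ranges
over a three-dimensional set, in which the positions that cause an intersection are a minority.
In this way (A2) forces corners to have density at least $c^2t^{-1.02}$, which is a
contradiction.

Three of the ingredients have precedents. Turning a piece of a ballistic path in order to reach
a contradiction is an idea of \cite{DH}. Counting the translations at which two lattice objects
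can be joined comes from Madras \cite{M}. The principle that a connected set of dimension close
to $1$ must be flat on many scales is due to Bishop and Jones \cite{BJ} and to Graczyk, Jones and
Mihalache \cite{GJM}; see also Aizenman and Burchard \cite{AB}. Section \ref{S3} proves the
discrete version of this principle that we need.

\section{Preparations}
\label{S2}

Section \ref{S2.1} deals with symmetries and sums of paths, Section \ref{S2.2} shows that points
where a set looks like two crossing lines are sparse, and Section \ref{S2.3} recalls the
travelling salesman theorem. We write $B(x,\rho)$ for the open Euclidean ball, and $C$ for
constants that depend on $d$ only. Two lines are \emph{transverse} if the angle $\phi$ between
their directions satisfies $\cos^2\phi\leq\frac56$. In that case $\phi>0.42$.

\subsection{Symmetries and sums of paths}
\label{S2.1}

\begin{lemma}
\label{sym}
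For all $u,u'\in\R^d$, the average of $(u\cdot\sigma u')^2$ over $\sigma\in G$ equals
$|u|^2|u'|^2/d$. Consequently, for any two lines $\ell,\ell'$, the lines $\ell$ and $\sigma\ell'$
are transverse for at least a fraction $\frac35$ of the elements $\sigma\in G$.
\end{lemma}

\begin{proof}
The average of the matrices $(\sigma u')(\sigma u')^T$ is symmetric and commutes with $G$. Its
eigenspaces are invariant under $G$, so it is a multiple of the identity, and its trace is
$|u'|^2$. The second claim follows from Markov's inequality, because $6/(5d)\leq\frac25$.
\end{proof}

\begin{lemma}
\label{sum}
Let three paths have ranges $E_1,E_2,E_3$ and end-to-end vectors $v_1,v_2,v_3$. If these vectors
span a parallelepiped of three-dimensional volume $\Delta>0$, then
$|E_1+E_2+E_3|\geq\Delta/15$.
\end{lemma}

\begin{proof}
Let the paths start at $0$, and interpolate them linearly to curves $g_i\colon[0,1]\to\R^d$. Let
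$\Pi$ be the orthogonal projection onto $H=\mathrm{span}(v_1,v_2,v_3)$, and put
$f(u_1,u_2,u_3)=\Pi\sum_ig_i(u_i)$. Then $f$ induces a map from $\R^3/\Z^3$ to
$H/(\Z v_1+\Z v_2+\Z v_3)$. This map is homotopic to the linear isomorphism between the two
tori, so it has degree $\pm1$ and is onto. Hence $f([0,1]^3)$ has volume at least $\Delta$. On
the other hand, $f([0,1]^3)$ is covered by the closed balls in $H$ of radius $\frac32$ centred
at the points of $\Pi(E_1+E_2+E_3)$, and each of these has volume less than $15$.
\end{proof}

\subsection{Crosses}
\label{S2.2}

Let $\theta\in(0,10^{-4}]$, $E\subset\Z^d$, $x\in\Z^d$ and $\rho>0$. We say that
\begin{itemize}
\item $E$ is \emph{flat} at $(x,\rho)$ if $E\cap B(x,2\rho)$ lies within distance $\theta\rho$ of
a line through $x$;
\item $E$ is \emph{thin} at $(x,\rho)$ if $E\cap B(x,\rho)$ lies within distance $5\theta\rho$ of
the union of two lines through $x$;
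\item $E$ has a \emph{cross} at $(x,\rho)$ if it is thin there for two transverse lines and, for
every $u\in[0,\rho/2]$, each of these lines contains a point at distance $u$ from $x$ that is
within distance $5\theta\rho$ of $E$.
\end{itemize}

\begin{lemma}
\label{make}
Let $\theta\rho\geq1$. For $i=1,2$, let $E_i$ be flat at $(a_i,\rho)$ with line $\ell_i$, where
$|a_i-x|\leq\theta\rho$. Let $E\subset E_1\cup E_2\cup B(x,\theta\rho)$.\\
(i) $E$ is thin at $(x,\rho)$.\\
(ii) If $\ell_1,\ell_2$ are transverse and each $E\cap E_i$ contains a path from
$B(x,\theta\rho)$ to the complement of $B(x,\rho/2)$, then $E$ has a cross at $(x,\rho)$.
\end{lemma}

\begin{proof}
Let $\ell_i'$ be the line through $x$ parallel to $\ell_i$. Then $E_i\cap B(x,\rho)$ is within
$2\theta\rho$ of $\ell_i'$, which gives (i). In (ii), the case $u<\theta\rho$ is clear because
$E$ meets $B(x,\theta\rho)$. For $u\in[\theta\rho,\rho/2]$, the $i$-th path has a site $y$ with
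$u\leq|y-x|<u+1$. Since $y$ is within $2\theta\rho$ of $\ell_i'$, one of the two points of
$\ell_i'$ at distance $u$ from $x$ is within $4\theta\rho+1\leq5\theta\rho$ of $y$.
\end{proof}

\begin{lemma}
\label{isol}
If $E$ has crosses at $(x,\rho)$ and $(x',\rho)$ and $|x-x'|\leq\rho/4$, then
$|x-x'|\leq10^6\,\theta\rho$.
\end{lemma}

\begin{proof}
Put $w=5\theta\rho$, $D=|x-x'|$ and $u=D/100$, and suppose that $D\geq10^5w$. There are unit
vectors $e,e'$ along the two lines at $x'$ such that each of $x'$, $x'+ue$, $x'+ue'$ is within
$w$ of $E\cap B(x,\rho)$. Each is therefore within $2w$ of one of the two lines $\ell,\ell'$ at
$x$. Say that $x'$ is within $2w$ of $\ell$. By transversality, its distance to $\ell'$ is at
least $(D-2w)/\sqrt6-2w\geq D/3$. So all three points are within $2w$ of $\ell$. Then $e$ and
$e'$ make angles with $\ell$ whose sines are at most $4w/u\leq0.004$. This contradicts the
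transversality at $x'$.
\end{proof}

Given $r>0$, put $\rho_k=\theta^kr$. Let $\cK\neq\emptyset$ and $\cJ$ be disjoint finite sets of
positive integers, and write
\begin{equation}
\label{sdef}
k^*=\max\cK,\qquad s=\rho_{k^*}.
\end{equation}
A point $x\in E$ has \emph{type $(\cK,\cJ)$ in $E$} if, for all $1\leq k<k^*$, the set $E$ is thin
at $(x,\rho_k)$ when $k\notin\cJ$ and has a cross at $(x,\rho_k)$ when $k\in\cK$.

\begin{lemma}
\label{cover}
There is a $C_0\geq3$, depending on $d$ only, such that the points of type $(\cK,\cJ)$ in $E$ that
lie in a given ball of radius $r$ can be partitioned into at most
\begin{equation}
\label{Mdef}
M=C_0^{k^*}\,\theta^{-d(|\cJ|+1)}\,\theta^{-(k^*-|\cK|)}
\end{equation}
sets of diameter at most $s/4$.
\end{lemma}

\begin{proof}
Start from a partition into at most $C\theta^{-d}$ sets of diameter at most $\rho_1/4$. For
$k=1,\dots,k^*-1$, split each set of diameter at most $\rho_k/4$ into sets of diameter at most
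$\theta\rho_k/4$. This can always be done with $C\theta^{-d}$ sets. If $k\notin\cJ$, then the set
lies in two tubes of radius $5\theta\rho_k$, and $C\theta^{-1}$ sets are enough. If $k\in\cK$,
then $C$ sets are enough, by Lemma \ref{isol}. Finally, exactly $k^*-|\cK|$ of the indices are
outside $\cK$.
\end{proof}

\subsection{The travelling salesman theorem}
\label{S2.3}

For a dyadic cube $Q\subset\R^d$, let $l(Q)$ be its side and $3Q$ the concentric cube of side
$3l(Q)$. For $\Gamma\subset\R^d$, let
\begin{equation}
b_\Gamma(Q)=\frac1{l(Q)}\,\inf_{\ell}\,\sup_{y\in\Gamma\cap3Q}\mathrm{dist}(y,\ell),
\end{equation}
where $\ell$ runs over all lines and $\sup\emptyset=0$.

\begin{theorem}[Jones \cite{J}, Okikiolu \cite{O}]
\label{tst}
If $\Gamma\subset\R^d$ is compact and connected, then
$\sum_Qb_\Gamma(Q)^2\,l(Q)\leq C\,\mathrm{length}(\Gamma)$, where the sum runs over all dyadic
cubes.
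\end{theorem}

\section{Flat points of a fast path}
\label{S3}

This section is deterministic. The measure in the following proposition is obtained from a
random descent through a tree of balls.

\begin{proposition}
\label{flat}
For all $\theta\in(0,10^{-4}]$ and $\eta\in(0,1)$ there exist $\delta\in(0,\eta]$ and
$r_0<\infty$, depending on $d,\theta,\eta$ only, such that the following holds for $r\geq r_0$.
Let $\gamma$ be a path of at most $r^{1+\delta}$ steps with range $E$, and let $x_0\in E$ be such
that $E\not\subset B(x_0,r)$. Then there is a measure $\mu$ on $E\cap B(x_0,r)$, of total mass at
least $\frac12$, with the following properties.\\
(i) $\mu(B(y,\rho))\leq r^{\eta}\rho/r$ for all $y\in\R^d$ and $\rho\geq1$.\\
(ii) For each $a$ in the support of $\mu$, there are at most $\eta\log r$ indices $k\geq1$ with
$\rho_k\geq1$ such that $E$ is not flat at $(a,\rho_k)$.\\
(iii) For each $a$ in the support of $\mu$ and each $k\geq1$ with $\rho_k\geq1$, at most
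$r^{3\eta}\rho_k$ times $i$ satisfy $\gamma_i\in B(a,2\rho_k)$.
\end{proposition}

\begin{proof}
Fix an integer $\Lambda$ with $\log\Lambda\geq240/\eta$. Let $K$ be a multiple of $100$, to be
chosen large depending on $d,\theta,\eta,\Lambda$, and let $\delta=\min\{\eta,1/\log K\}$. Put
$R_j=K^{-j}r$, and let $J$ be the largest index with $R_J\geq1$, so that $J\leq\log r/\log K$.
Note that from every $x\in E$ there is a path in $E$ that leaves $B(x,r/2)$.

\medskip\noindent
{\bf Step 1.} We build a tree of points of $E$ with root $x_0$. Let $x$ belong to generation
$j<J$, and abbreviate $R=R_j$ and $R'=R_{j+1}$. Let $\cN(x)$ be a maximal subset of
$E\cap B(x,R/2)$ with mutual distances at least $3R'$. If $|\cN(x)|\geq\Lambda K$, then we call
$x$ \emph{crowded}, and take $\Lambda K$ points of $\cN(x)$ as its children. Otherwise we call $x$
\emph{sparse}, and take as its children points $y_1,\dots,y_{K/100}\in E$ with
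\begin{equation}
\label{children}
4iR'\leq|y_i-x|<4iR'+1.
\end{equation}
In both cases the balls of radius $R'$ around the children are disjoint and contained in
$B(x,R)$. Hence the balls of radius $R_j$ around the points of generation $j$ are disjoint.

Choose $x_1,\dots,x_J$ successively, each uniformly among the children of the previous one, and
let $\mu_0$ be the law of $x_J$. A given point of generation $j$ is chosen with probability at
most $(100/K)^j\leq100^JR_j/r$. For $1\leq\rho\leq r$, pick $j\leq J$ with
$\rho\leq R_j\leq K\rho$. A ball of radius $\rho$ meets at most $3^d$ balls of generation $j$, so
its mass is at most $3^dK\,100^J\rho/r$. If $K^{\eta/2}\geq100$ and $r$ is large, then $\mu_0$
therefore satisfies (i). For $\rho>r$ this bound is trivial.

\medskip\noindent
{\bf Step 2.} Let $\bar J$ be the expected number of crowded points among $x_0,\dots,x_{J-1}$.
Since $x_J$ determines the entire descent, its entropy equals
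$J\log(K/100)+\bar J\log(100\Lambda)$. This is at most $\log|E|\leq(1+\delta)\log r+1$. Using
$J\log K\geq\log r-\log K$, we get, for $r$ large,
\begin{equation}
\bar J\log\Lambda\leq\delta\log r+J\log100+\log K+1\leq6\log r/\log K.
\end{equation}
Each interval $(R_{j+1},R_j]$ contains at most $2\log K$ of the scales $\rho_k$. So the expected
number of scales that lie in an interval $(R_{j+1},R_j]$ with $x_j$ crowded is at most
$12\log r/\log\Lambda\leq\frac1{20}\eta\log r$.

\medskip\noindent
{\bf Step 3.} Let $x$ be a sparse point of generation $j<J$. We construct a compact connected
set $\Gamma$, of length at most $C\Lambda R$, that comes within $3R'$ of every point of
$E\cap B(x,R/4)$.

Join two points of $\cN(x)$ by a segment when their distance is at most $7R'$. The degrees in
this graph are at most $C$, so its total length is at most $C\Lambda KR'=C\Lambda R$. To each
site of $E\cap B(x,R/2)$ assign a point of $\cN(x)$ within distance $3R'$. Neighbouring sites are
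assigned equal or adjacent points. Keep only the components containing a point that is assigned
to a site of $E\cap B(x,R/4)$. From such a site a path in $E$ leads out of $B(x,R/2)$, so each of
these components has diameter at least $R/4-7R'\geq R/8$. There are therefore at most $C\Lambda$
of them. Joining each of them to $x$ by a segment gives $\Gamma$.

\medskip\noindent
{\bf Step 4.} Condition on $x_j=x$, with $x$ sparse. Let $\rho=\rho_k$ satisfy
$100R'/\theta\leq\rho\leq R/100$. Let $Q$ be the dyadic cube with $l(Q)\in[3\rho,6\rho)$ that
contains $x_{j+1}$. We claim that
\begin{equation}
\label{claim}
b_\Gamma(Q)<\theta/24\quad\Longrightarrow\quad E\text{ is flat at }(x_J,\rho).
\end{equation}
Indeed, $|x_J-x_{j+1}|<R'$ and $|x_{j+1}-x|<R/20$. So every site of $E\cap B(x_J,2\rho)$ lies in
$B(x,R/4)$, and is within $3R'$ of a point of $\Gamma\cap B(x_{j+1},3\rho)\subset\Gamma\cap3Q$.
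All these sites, including $x_J$, are therefore within $\theta\rho/4+3R'\leq\theta\rho/2$ of one
line. The parallel line through $x_J$ proves \eqref{claim}.

By \eqref{children}, a given cube $Q$ with $l(Q)\geq R'$ contains $x_{j+1}$ with conditional
probability at most $Cl(Q)/R$. Different values of $k$ use cubes of different sides. By Theorem
\ref{tst}, the conditional expectation of the number of scales in $[100R'/\theta,R/100]$ at which
flatness fails is thus at most
\begin{equation}
\frac CR\sum_{Q\colon b_\Gamma(Q)\geq\theta/24}l(Q)\leq C\Lambda\theta^{-2}.
\end{equation}
The interval $(R',R]$ contains at most three further scales. Summing over $j$, we find that the
sparse points contribute at most $C\Lambda\theta^{-2}\log r/\log K$ non-flat scales in
expectation. This is at most $\frac1{20}\eta\log r$ when $K$ is large.

\medskip\noindent
{\bf Step 5.} At most $2\log K\leq\frac1{20}\eta\log r$ scales lie in $[1,R_J]$. By Steps 2 and 4
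and Markov's inequality, $a=x_J$ violates the bound in (ii) with probability at most
$\frac3{20}$. For a given $k$, it violates the bound in (iii) with probability at most
\begin{equation}
\frac1{r^{3\eta}\rho_k}\sum_i\mu_0\big(B(\gamma_i,2\rho_k)\big)\leq4r^{\delta-2\eta}\leq4r^{-\eta},
\end{equation}
and there are at most $\log r$ values of $k$. For $r$ large we may therefore take for $\mu$ the
restriction of $\mu_0$ to the points that satisfy both bounds.
\end{proof}

\section{Proof of Theorem \ref{main}}
\label{S4}

In Section \ref{S4.1} we define corners and state an upper and a lower bound on their total
probability. These bounds are proved in Sections \ref{S4.2} and \ref{S4.3}, and are combined in
Section \ref{S4.4}.

\subsection{Upper and lower bounds on the density of corners}
\label{S4.1}

With $C_0$ from Lemma \ref{cover}, fix
\begin{equation}
\theta=C_0^{-1000},\qquad\eta=\frac1{3000\,d\log(1/\theta)},
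\end{equation}
and let $\delta\leq\eta$ be given by Proposition \ref{flat}. These constants depend on $d$ only.
Below, $n$ is large, which always means larger than a constant that depends on $d$ only (note
that $|G|\leq2^dd!$). Put
\begin{equation}
r=n^{1/(1+\delta)},\qquad t=r^{1/3},\qquad n'=\lceil tr^\delta\rceil,\qquad
N=\max\{k\colon\rho_k\geq100n'\}.
\end{equation}
Then
\begin{equation}
\label{num1}
t^{1.99}\leq\theta^{-N}\leq t^2,\qquad 3^N\leq C_0^N\leq t^{0.002},\qquad
r^{10\eta}\leq t^{0.001}.
\end{equation}

A type $(\cK,\cJ)$ is \emph{admissible} if $\cK,\cJ\subset\{1,\dots,N\}$, $|\cK|\geq0.59N$ and
$|\cJ|\leq2\eta\log r$. There are at most $3^N$ admissible types. The bound on $|\cJ|$ gives
$\theta^{-d|\cJ|}\leq t^{0.002}$, and hence $|\cJ|\leq0.001N$. Moreover,
\begin{equation}
\theta^{-(k^*-|\cK|)}=\theta^{|\cK|}r/s\leq\theta^{-0.41N}\leq t^{0.82},
\qquad\theta^{|\cK|}\leq t^{-1.17}.
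\end{equation}
So, for an admissible type, the quantities in \eqref{sdef} and \eqref{Mdef} satisfy
\begin{equation}
\label{num2}
s\geq100n',\qquad M\leq t^{0.83},\qquad Ms/r\leq t^{-1.16}.
\end{equation}

Consider a rooted path $\gamma=(\gamma_i)_{-u\leq i\leq w}$, with $\gamma_0=0$, that is outside
$B(0,r)$ at the times $-u$ and $w$ and at no other time. Let $E^+$ be its range. Let $E^-$ be the
range of its longest sub-path that includes time $0$ and stays in $B(0,r/4)$. We call $\gamma$ a
\emph{corner of type $(\cK,\cJ)$} if
\begin{itemize}
\item[(C1)] the origin has type $(\cK,\cJ)$ in every set $E$ with $E^-\subset E\subset E^+$;
\item[(C2)] at most $3r^{3\eta}s$ times $i$ satisfy $\gamma_i\in B(0,s)$.
\end{itemize}
Let $\cC$ be the set of corners of admissible type.

\begin{proposition}
\label{ub}
For $n$ large, $\sum_{\gamma\in\cC}p(\gamma)\leq t^{-1.15}$.
\end{proposition}

\begin{proposition}
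\label{lb}
For $n$ large, if $\P(D_n\geq6r)\geq r^{-\delta}$, then
$\sum_{\gamma\in\cC}p(\gamma)\geq c^2\,t^{-1.02}$.
\end{proposition}

\subsection{Proof of Proposition \ref{ub}}
\label{S4.2}

Only stationarity is used here. Fix an admissible type. Call $i$ a \emph{corner time} if
$(X_{i+j}-X_i)_{-u\leq j\leq w}$ is a corner of this type for some $u,w$. There is at most one
such pair $u,w$. Hence the probability that $i$ is a corner time is the sum of $p(\gamma)$ over
the corners of this type.

Let $I$ be the largest time interval containing $0$ on which $X$ stays in $B(0,r/2)$, and let
$E=X(I)$. Let $i\in[0,r/10]$ be a corner time. Then $i\in I$ and
\begin{equation}
B(X_i,r/4)\subset B(0,r/2)\subset B(X_i,r).
\end{equation}
So $E-X_i$ lies between the sets $E^-$ and $E^+$ of the corner at $i$. By (C1), $X_i$ has the
given type in $E$. By Lemma \ref{cover}, the positions at the corner times in $[0,r/10]$ therefore
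fall into at most $M$ sets of diameter at most $s/4$.

The corner at any of these times extends over all of $[0,r/10]$. By (C2), each of the sets thus
accounts for at most $3r^{3\eta}s$ corner times. Taking expectations, we see that $0$ is a corner
time with probability at most $30r^{3\eta}Ms/r$. Summing over the types and using \eqref{num1}
and \eqref{num2}, we obtain
\begin{equation}
\sum_{\gamma\in\cC}p(\gamma)\leq30\,r^{3\eta}\,3^N\,t^{-1.16}\leq t^{-1.15}.
\end{equation}
\hfill$\square$

\subsection{Proof of Proposition \ref{lb}}
\label{S4.3}

In this section a path and its range are denoted by the same letter.

\medskip\noindent
{\bf Step 1.} We first show that
\begin{equation}
\label{short}
\P(D_{n'}\geq t)\geq r^{-2\delta}.
\end{equation}
Cover $[0,n]$ by at most $2n/n'$ consecutive blocks of $n'$ steps. Call a block fast if during it
the walk gets to distance at least $t$ from its position at the start of the block. The other
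blocks contribute at most $2nt/n'\leq2r$ to $D_n$. So on $\{D_n\geq6r\}$ at least $4r/n'$ blocks
are fast. Taking expectations gives $(2n/n')\,\P(D_{n'}\geq t)\geq4r^{1-\delta}/n'$, which implies
\eqref{short}.

Let $U,V,W$ be independent copies of the walk, with $n$, $n$ and $n'$ steps. With probability at
least $r^{-4\delta}$, both $U$ and $V$ reach distance $6r$ from their starting points and $W$
reaches distance $t$. In Steps 2--5 we fix such a realisation.

\medskip\noindent
{\bf Step 2.} Apply Proposition \ref{flat} to $U$, with $x_0$ at distance at least $3r$ from the
\emph{first} point of $U$. Apply it also to $V$, with $x_0$ at distance at least $3r$ from the
\emph{last} point of $V$. This gives measures $\mu_U$ and $\mu_V$, supported at distance at least
$2r$ from these respective endpoints. Whenever $U$ or $V$ is flat at a point and a scale, fix a
line that witnesses this.

For $a$ and $b$ in the two supports, let $\cJ$ be the set of $k\leq N$ such that $U$ is not flat
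at $(a,\rho_k)$ or $V$ is not flat at $(b,\rho_k)$. Then $|\cJ|\leq2\eta\log r$. For
$\sigma\in G$, let $\cK$ be the set of the remaining $k\leq N$ for which the line of $U$ and the
image under $\sigma$ of the line of $V$ are transverse. By Lemma \ref{sym}, some $\sigma$ gives
$|\cK|\geq\frac35(N-|\cJ|)\geq0.59N$. Consequently, one $\sigma$ and one admissible type
$(\cK,\cJ)$ are shared by a set of pairs $(a,b)$ of $\mu_U\otimes\mu_V$-measure at least
$1/(4|G|3^N)$. Fix them, and replace $V$, $\mu_V$ and the points $b$ by their images under
$\sigma$.

Among these pairs, choose a maximal family $\cP$ in which any two distinct members $(a,b)$ and
$(\tilde a,\tilde b)$ satisfy $|a-\tilde a|\geq s$ or $|b-\tilde b|\geq s$. The sets
$B(a,s)\times B(b,s)$ with $(a,b)\in\cP$ cover all the pairs, so Proposition \ref{flat}(i) gives
\begin{equation}
\label{Pcard}
|\cP|\geq\frac{r^{-2\eta}}{4|G|3^N}\Big(\frac rs\Big)^2.
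\end{equation}

\medskip\noindent
{\bf Step 3.} Let $(a,b)\in\cP$. Let $U_a$ be a path in $U$ that starts at $a$ and is stopped on
leaving $B(a,s/100)$, and define $V_b$ likewise. Since $k^*\in\cK$, the end-to-end vectors
$v_1,v_2$ of these two paths deviate from two transverse lines by angles whose sines are at most
$100\theta\leq0.01$. They therefore span a parallelogram of area at least $s^2/C$.

Let $\widehat W$ be $W$ stopped on reaching distance $t$, and let $v_3$ be its endpoint. As
$d\geq3$, there is a unit vector $u$ orthogonal to $v_1$ and $v_2$. By Lemma \ref{sym}, there is a
$\tau=\tau(a,b)\in G$ with $|u\cdot\tau v_3|\geq t/\sqrt d$. Put
\begin{equation}
Z(a,b)=U_a-V_b+\tau\widehat W.
\end{equation}
By Lemma \ref{sum} and the bound $n'\leq s/100$,
\begin{equation}
\label{Zcard}
|Z(a,b)|\geq s^2t/C,\qquad|z-(a-b)|\leq s/20\quad\forall\,z\in Z(a,b).
\end{equation}

\medskip\noindent
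{\bf Step 4.} We claim that a given $z$ belongs to $Z(a,b)$ for at most $M$ pairs $(a,b)\in\cP$.
For such a pair, $|a-(b+z)|\leq s/20\leq\theta\rho_k$ for all $k<k^*$. By Lemma \ref{make}, $a$
has type $(\cK,\cJ)$ in the set $U\cup(V+z)$, which does not depend on the pair. By Lemma
\ref{cover}, the points $a$ fall into at most $M$ sets of diameter at most $s/4$. If two of the
pairs have their first points in the same set, then their second points are within $s/4+s/10<s$
of each other, and so the two pairs coincide. This proves the claim.

Call $(a,b,z)$ a \emph{good triple} if $(a,b)\in\cP$, $z\in Z(a,b)$ and $U\cap(V+z)=\emptyset$.
The last condition excludes at most $(n+1)^2$ values of $z$. By \eqref{Pcard}, \eqref{Zcard},
\eqref{num1} and \eqref{num2}, the number of good triples is at least
\begin{equation}
\label{good}
\frac{r^{2-2\eta}\,t}{C\,3^N}-M(n+1)^2
\geq\frac{r^2\,t^{0.997}}C-4r^2\,t^{0.831}\geq r^2\,t^{0.99}.
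\end{equation}

\medskip\noindent
{\bf Step 5.} We turn each good triple into a corner. Write $z=a'-b'+y$ with $a'\in U_a$,
$b'\in V_b$ and $y\in\tau\widehat W$. The path $a'+\tau\widehat W$ starts in $U$ and visits
$b'+z\in V+z$. Stop it at its first visit to $V+z$, at the site $x'$ say. Let $\gamma^0$ be its
portion from its last earlier visit to $U$, at the site $x$ say, up to that moment. Then
$\gamma^0$ has at most $n'$ steps, and meets $U\cup(V+z)$ only at its first and its last time.
Both $x$ and $x'$ are within $s/20$ of $a$ and of $b+z$.

Let $\gamma^-$ be the portion of $U$ that ends at the first visit to $x$, and begins at the last
earlier time at which $U$ is outside $B(x,r)$. Let $\gamma^+$ be the portion of $V+z$ that begins
at the last visit to $x'$, and ends at the next time at which $V+z$ is outside $B(x,r)$. Both
exist, by the choice of the supports in Step 2. Let $\gamma=\gamma^-\gamma^0\gamma^+$, rooted at
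its visit to $x$. Since $U\cap(V+z)=\emptyset$, assumption (A2) applies first at $x$ and then at
$x'$, and gives
\begin{equation}
\label{glue}
p(\gamma)\geq c^2\,p(\gamma^-)\,p(\gamma^0)\,p(\gamma^+).
\end{equation}

We check that $\gamma-x$ is a corner of type $(\cK,\cJ)$. Let $k<k^*$, so that
$\theta\rho_k\geq s$. The range of $\gamma$ is contained in $U\cup(V+z)\cup B(x,\theta\rho_k)$.
The set $x+E^-$ contains a portion of $\gamma^-$ and a portion of $\gamma^+$ that both connect
$B(x,\theta\rho_k)$ to the complement of $B(x,\rho_k/2)$. So (C1) follows from Lemma \ref{make}.
Next, $B(x,s)$ is contained in both $B(a,2s)$ and $B(b+z,2s)$. By Proposition \ref{flat}(iii),
$\gamma$ is in $B(x,s)$ at no more than $2r^{3\eta}s+n'+1\leq3r^{3\eta}s$ times, which is (C2).

To the good triple we attach its \emph{record}. This consists of $\sigma$, $\tau$, the corner
$\gamma-x$, the number of steps of $\gamma^0$, and the times at which the three pieces start in
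$U$, $W$ and $V$. Given $U,V,W$, the record determines the sites $x\in U$ and $x'-z\in V$ as well
as the vector $x'-x$, and hence $z$. It also determines $(a,b)$, as the only member of $\cP$ with
$|a-x|\leq s/20$ and $|b-(x'-z)|\leq s/20$. So distinct good triples have distinct records.

\medskip\noindent
{\bf Step 6.} We now let $U,V,W$ be random again. For a given record to occur, each of the three
walks has to follow prescribed steps from a prescribed time on. By independence, stationarity and
(A1), this has probability $p(\gamma^-)p(\gamma^0)p(\gamma^+)$. For a record that can occur, this
is at most $c^{-2}p(\gamma)$, by \eqref{glue}. A given corner appears in at most
$|G|^2\,n'\,(n+1)^2(n'+1)\leq Cr^{2+4\delta}t^2$ records. Comparing the resulting upper bound on
the expected number of records with the lower bound from Step 1 and \eqref{good}, we get
\begin{equation}
r^{-4\delta}\,r^2\,t^{0.99}\leq C\,r^{2+4\delta}\,t^2\,c^{-2}\sum_{\gamma\in\cC}p(\gamma).
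\end{equation}
Since $Cr^{8\delta}\leq t^{0.01}$ for $n$ large, the proposition follows. \hfill$\square$

\subsection{Completion of the proof}
\label{S4.4}

(i) Let $n$ be large and $n\geq c^{-50}$. Since $t\geq n^{0.33}$, we have
$c^2\geq n^{-0.04}>t^{-0.13}$. So the conclusions of Propositions \ref{ub} and \ref{lb} cannot
both hold, and therefore $\P(D_n\geq6r)<r^{-\delta}$. Put $\gep=\delta/2$. For $n$ large we have
$6r\leq n^{1-\gep}$ and $r^{-\delta}\leq n^{-\gep}$, which gives the first claim. The second claim
follows because $D_n\leq n$.

\medskip\noindent
(ii) Let $h_k=X_k\cdot e_1$ and $T=\lfloor n^{1/(1-\gep)}\rfloor\geq n$. By (i), the probability
that $h$ reaches $n$ by time $T$ is at most $T^{-\gep}\leq n^{-\gep}$. If $h$ reaches $n$ only
later, and has stayed positive meanwhile, then the event $F_0$ occurs, where
\begin{equation}
F_i=\{0<h_{i+k}-h_i<n\ \text{ for all }1\leq k\leq T\}.
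\end{equation}
Along the times $i\in[0,T]$ at which $F_i$ occurs, the values $h_i$ are strictly increasing and
lie in $(h_T-n,h_T]$. So there are at most $n$ such times. By stationarity,
$\P(F_0)\leq n/(T+1)\leq n^{-\gep}$. \hfill$\square$

\section{Proof of Theorems \ref{inter} and \ref{gas}}
\label{S5}

In both cases we exhibit a stationary sequence of steps and verify (A2).

\subsection{Proof of Theorem \ref{inter}}

{\bf Step 1.} View the rings in $[0,\beta)$ as independent Poisson processes on the circle
$\R/\beta\Z$, one for each edge. A \emph{crossing} is a triple $(x,y,u)$ such that the edge
$\{x,y\}$ rings at $u$. Its \emph{successor} is the crossing $(y,y',u')$ given by the next ring on
an edge at $y$. If there is no other ring on an edge at $y$, then this is the same ring after a
full turn. Almost surely, the successor map is a bijection of the set of crossings, and it
commutes with translations. Its orbits list the jumps of the cyclic-time random walk (see Angel
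\cite{A} and \cite{ES}).

Define a probability law on configurations with a distinguished crossing by
\begin{equation}
\label{palm}
\widehat\E(F)=\frac1{2d\beta}\,\E\Big(\sum_{\text{crossings }(0,y,u)}F(0,y,u)\Big).
\end{equation}
By the Mecke formula, this amounts to choosing $y$ and $u$ uniformly and adding a ring on
$\{0,y\}$ at $u$. Let $(\xi_k)_{k\in\Z}$ be the steps along the orbit of the distinguished
crossing, with $\xi_1=y$. Because the successor map is a bijection that commutes with
translations, the mass transport principle shows that this sequence is stationary. It satisfies
(A1), with $G$ the group of all signed permutation matrices.

We have $p(\gamma)=q(\gamma)/(2d)$, where $q(\gamma)$ is the probability that, after a ring is
added on the first edge of $\gamma$, the orbit starting with the corresponding crossing follows
$\gamma$. This probability does not depend on the time of the added ring.

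\medskip\noindent
{\bf Step 2.} Let $\gamma,\gamma'$ and $x$ be as in (A2). We may assume that both paths have at
least one step. Let $f$ be the first edge of $\gamma'$. Add a ring on the first edge of $\gamma$,
and explore the orbit by inspecting the edges at the current site from the time of arrival up to
the next ring. Outside the inspected region, the rings remain Poisson.

Suppose that the orbit has followed $\gamma$ and has just arrived at $x$, at time $u$. No part of
$f$ has been inspected, and the only known ring on an edge at $x$ is the one just used. So the
conditional density of the event that the next ring occurs on $f$ at time $u+w$ is at least
$e^{-2dw}$, for $0<w<\beta$.

Condition on this event too. All the rings found before the one on $f$ lie on edges of $\gamma$,
which do not touch $\gamma'\setminus\{x\}$. For the continuation along $\gamma'$, the only effect
of the conditioning is thus to delete the Poisson rings in the inspected region. This region
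meets no edge of $\gamma'$ other than $f$, and $\gamma'$ uses $f$ for its first step only. The
event that the orbit follows $\gamma'$ is preserved when rings that it does not use are deleted.
So its conditional probability is at least $q(\gamma')$. Altogether,
\begin{equation}
q(\gamma\gamma')\geq q(\gamma)\,\frac{1-e^{-2d\beta}}{2d}\,q(\gamma'),
\end{equation}
which is (A2) with $c=1-e^{-2d\beta}$.

\medskip\noindent
{\bf Step 3.} Return to the original law. Let $Y$ be the walk that starts from $0$ at time $0$
and crosses every ring it meets, the rings being repeated with period $\beta$. Then
$Y(k\beta)=\pi_\beta^k(0)$. Let $L$ be the number of jumps of $Y$ up to time $n\beta$. In the first
period $Y$ is a simple random walk of rate $2d$, so it makes a Poisson number of jumps with mean
$2d\beta$. The number of jumps in any later period has the same law, by mass transport applied to
the bijection $\pi_\beta^k$. Hence $\E(L^4)\leq C_{d,\beta}\,n^4$.

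If $Y$ jumps at all, then it follows the orbit of one of the crossings in the sum in
\eqref{palm}. Take $l=\lceil n^{1+\gep/4}\rceil$. For $n\geq\max\{n_0,c^{-50}\}$, Theorem
\ref{main}(i) gives
\begin{equation}
\E\Big(\max_{0\leq k\leq n}|\pi_\beta^k(0)|^2\Big)
\leq2d\beta\,\widehat\E(D_l^2)+\E\big(L^2\,1\{L>l\}\big)
\leq4d\beta\,l^{2-\gep}+C_{d,\beta}\,n^4\,l^{-2}.
\end{equation}
Both terms are $O(n^{2-\gep/2})$. Smaller values of $n$ are absorbed into the constant.
\hfill$\square$

\subsection{Proof of Theorem \ref{gas}}

The pair formed by the particle state and the medium seen from the particle starts with law
$m\otimes\nu^{\otimes\Z^d}$. This law is preserved when the medium is shifted by $v(s)$, and
again when $\Phi$ is applied at the origin. So the steps $(\xi_k)_{k\geq1}$ are stationary, and
they extend to a stationary sequence indexed by $\Z$.

Let $\gamma,\gamma'$ and $x$ be as in (A2), with at least one step each, and condition on the
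particle following $\gamma$. When it arrives at $x$, none of the scatterers on $\gamma'$ has been
used, so these are still independent with law $\nu$ and independent of the particle state. The
first step of $\gamma'$ does not reverse the last step of $\gamma$, because the two paths share
only $x$. By ellipticity, the law of the particle state after the collision at $x$ therefore
dominates $c\,m$ on the set of states whose velocity is the first step of $\gamma'$.

Whether the particle goes on to follow $\gamma'$ depends only on this state and on the scatterers
on $\gamma'\setminus\{x\}$, which are independent of it. The conditional probability that it does
so is thus at least $c\,p(\gamma')$. Hence (A2) holds, and Theorem \ref{main} applies.
\hfill$\square$

\end{document}
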